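\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{Teo}{Theorem}[section]
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Lema}[Teo]{Lemma}
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\PH}{\mathrm{PH}^1_+(M)}

\title{On equilibrium states for generic partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider partially hyperbolic diffeomorphisms that preserve an orientation of their one dimensional central bundle. We prove that, for a $C^1$-generic transitive map of this kind, every H\"older continuous potential has at most two ergodic equilibrium states. They are hyperbolic, and have positive entropy and full support. When there are two, their central exponents have opposite signs. We assume neither small variation nor a pressure gap, and one residual set of maps serves for all potentials. The bound two is attained unless the map is Anosov.
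\end{abstract}

\maketitle

\section{Introduction}

Thermodynamic Formalism selects, among the many invariant measures of a chaotic system, those that best balance entropy against a given potential.

\begin{Def}
Let $f$ be a homeomorphism of a compact metric space and let $\phi$ be a continuous function. An invariant probability $\mu$ is an \emph{equilibrium state} for $(f,\phi)$ if it attains the \emph{pressure}
$$P(f,\phi)=\sup\Big\{h_\eta(f)+\int\phi\,d\eta\ :\ \eta\text{ is an invariant probability}\Big\}.$$
\end{Def}

By the work of Sinai, Ruelle and Bowen (see \cite{Bo75}), a transitive Anosov diffeomorphism has exactly one equilibrium state for each H\"older continuous potential, and this measure has positive entropy and full support. It is natural to ask what replaces this theorem when one central direction is allowed both to contract and to expand.

The horseshoes of D\'iaz, Horita, Rios and Sambarino \cite{DHRS} were an early test. Leplaideur, Oliveira and Rios \cite{LOR} found a phase transition there, so uniqueness can fail. Arbieto and Prudente \cite{AP} recovered it for potentials that depend only on the unstable direction. Rios and Siqueira \cite{RS} recovered it for potentials that do not depend on this direction and have small variation.

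For transitive diffeomorphisms, the results have been of three kinds. The first concerns the zero potential. Rodriguez Hertz, Rodriguez Hertz, Tahzibi and Ures \cite{RRTU}, and Buzzi, Fisher and Tahzibi \cite{BFT}, found open classes with finitely many ergodic measures of maximal entropy, with central exponents of both signs. The second requires a gap. Climenhaga, Fisher and Thompson \cite{CFT} treated Ma\~n\'e's examples under an inequality between pressures. Mongez and Pacifico \cite{MP} treated potentials whose variation is smaller than the difference between the unstable and stable entropies. The third restricts both the map and the potential along the central direction \cite{CPZ,CRH}. For the related notion of equilibrium $u$-state, Ures, Viana, Yang and Yang \cite{UVYY} proposed generic finiteness, for a given H\"older potential, as a long term goal.

Here we obtain a counterpart of the Sinai--Ruelle--Bowen theorem with no restriction on the H\"older potential. For a $C^1$-generic transitive partially hyperbolic diffeomorphism that preserves an orientation of its one dimensional center, there is at most one ergodic equilibrium state with positive central exponent, at most one with negative exponent, and none with zero exponent. The dimension is arbitrary, and no central foliation is needed.

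The difficulty is to exclude zero exponents for all potentials at once. This includes potentials that might freeze the system on a measure of zero entropy, where no gap is available. We compare two estimates for the oscillation of the logarithm of the central derivative. After a typical small translation along the center, this oscillation is sublinear, with an explicit bound, for every non-hyperbolic equilibrium state. On the other hand, we construct a perturbation at a microscopic scale $r$ that makes it linear over time $K\log(1/r)$, for an arbitrarily large constant $K$.

Several ingredients come from earlier work. We rely on the description of generic strong foliations by Crovisier and Potrie \cite{CP}, and on uniqueness within a homoclinic class \cite{BCS,BO,LOP}. The growth of disks at hyperbolic times is from \cite{ABV}. Tahzibi and Yang \cite{TY} used the comparison of entropy with unstable entropy to control central exponents. Our perturbation is in the spirit of the tower constructions of mode-locking in \cite{ABD,Zh}. It uses Krieger's markers \cite{Kr} and a weighted form of the small boundary idea of \cite{SW}.

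The results are stated in section~\ref{s.main}. In section~\ref{s.disks} we estimate partition sums. Section~\ref{s.hyp} deals with hyperbolic equilibrium states and with limits of equilibrium states. The sublinear estimate is proved in section~\ref{s.osc}, and the perturbation is constructed in section~\ref{s.B}. In section~\ref{s.uniq} we finish the proofs.

\section{Main results}\label{s.main}

Let $M$ be a closed connected Riemannian manifold of dimension $d$. A $C^1$ diffeomorphism $f$ is \emph{partially hyperbolic} if it has a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ into non-trivial bundles, with $E^s$ uniformly contracted and $E^u$ uniformly expanded. We denote by $\PH$ the $C^1$-open set of such maps for which $\dim E^c=1$ and $Df$ preserves an orientation of $E^c$. We write
$$\lambda_f(x)=\log\|Df|_{E^c(x)}\|,\qquad\lambda^c(\mu)=\int\lambda_f\,d\mu .$$
An ergodic measure $\mu$ is \emph{hyperbolic} if $\lambda^c(\mu)\neq0$.

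\begin{maintheorem}\label{A}
There is a residual set $\mathcal R\subset\PH$ such that, for every transitive $f\in\mathcal R$ and every H\"older continuous $\phi\colon M\to\mathbb R$:
\begin{enumerate}
\item $(f,\phi)$ has one or two ergodic equilibrium states;
\item each of them is hyperbolic, and has positive entropy and full support;
\item if there are two, their central exponents have opposite signs.
\end{enumerate}
\end{maintheorem}

In particular $P(f,\phi)>\max_\mu\int\phi\,d\mu$ for every H\"older continuous $\phi$. Thus the inequality that small variation is usually assumed to guarantee is generically automatic.

The main step is the next result, which gives an open set of maps for each bounded set of potentials. Let $\mathcal T\subset\PH$ be the open set of robustly transitive maps.

\begin{maintheorem}\label{B}
Let $0<\alpha\le1$ and let $\K$ be a closed ball in $C^\alpha(M)$. There is an open and dense set $\mathcal O_\K\subset\mathcal T$ with the following property. For each $f\in\mathcal O_\K$ there is $c>0$ such that every ergodic equilibrium state $\mu$ of every $\phi\in\K$ satisfies
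$$|\lambda^c(\mu)|\geq c\qquad\text{and}\qquad h_\mu(f)\geq c .$$
\end{maintheorem}

Arbieto, Britto and Rego \cite{ABR} showed that generic non-transitive diffeomorphisms have H\"older phase transitions. In our class, the transitive case is as follows.

\begin{maintheorem}\label{C}
A transitive $f\in\mathcal R$ either is Anosov, or has a $C^\infty$ potential with exactly two ergodic equilibrium states.
\end{maintheorem}

The perturbation behind Theorem~\ref{B} is small only in the $C^1$ topology. The orientation is used to push all orbits in the same central direction. We do not treat the $C^r$ topologies, $r>1$, or maps that preserve no central orientation.

We now recall the result that reduces the proofs to a convenient class. Let $W^s$ and $W^u$ be the strong foliations, and let $W^*_\delta(x)$ be the closed leafwise ball of radius $\delta$. Birkhoff sums are denoted by $S_n$. Following Pujals and Sambarino \cite{PS}, $f$ has \emph{property SH} if there are $\chi_0,C_0>0$ such that every disk $W^u_1(x)$ contains a point $y$ with
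\begin{equation}\label{SH}
S_k\lambda_f(f^ly)\geq k\chi_0-C_0\qquad\text{for all }k,l\geq0 .
\end{equation}
This property is $C^1$-open, with locally uniform constants \cite{PS}. Let $\mathcal S\subset\mathcal T$ be the interior of the set of maps $f$ such that all leaves of $W^s$ and $W^u$ are dense, and both $f$ and $f^{-1}$ have property SH.

\begin{Teo}[{\cite[Theorems A and C, Remark 1.1(a)]{CP}}]\label{t.CP}
Every map in an open and dense subset of $\PH$ has a proper trapping region, or is a transitive Anosov diffeomorphism, or belongs to $\mathcal S$.
\end{Teo}

\section{Disks and partition sums}\label{s.disks}

\subsection{Conventions}

We fix $f_0\in\mathcal S$ and a ball $\K\subset C^\alpha(M)$, which is compact in the uniform norm $\|\cdot\|_0$. We also fix a small neighborhood $\U\subset\mathcal S$ of $f_0$, which will be reduced finitely many times. The letters $C$ and $c$ denote positive constants that depend only on $\U$, $\K$ and the auxiliary objects fixed at the start of section~\ref{s.osc}. The hypotheses are symmetric, so each statement also applies to inverse maps.

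In an adapted metric there are $\nu<1$ and $A\geq2$ such that, for $g\in\U$, the maps $g^{\pm1}$ are $A$-Lipschitz and
\begin{equation}\label{dom}
\|Dg|_{E^s}\|\le\nu\min\{1,e^{\lambda_g}\},\qquad
\|(Dg|_{E^u})^{-1}\|\le\nu\min\{1,e^{-\lambda_g}\}.
\end{equation}
We say that $g$ has \emph{size} $\Lambda$ if it is $C^2$ with second derivatives bounded by $\Lambda$. We always take $\Lambda$ larger than a suitable constant. By the usual proof of H\"older continuity, the invariant bundles of such a map, and hence $\lambda_g$, are $\theta$-H\"older with constant $C\Lambda$. Here $\theta\in(0,1]$ depends only on $\U$.

A \emph{$cu$-disk} of radius $a$ is a compact ball of radius $a$ in a $C^1$ submanifold of dimension $\dim E^u+1$ that is tangent to a fixed narrow invariant cone field around $E^c\oplus E^u$. All radii are small. We measure them with the norm $\max\{\|v^c\|,\|v^u\|\}$, which is uniformly equivalent to the Riemannian norm on the cones. By \eqref{dom}, for a $cu$-disk $\Delta$ of radius $a$ centered at $z$,
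\begin{equation}\label{grow}
\lambda_g\geq\ell\text{ on }\Delta\ \Longrightarrow\ g(\Delta)\text{ contains a $cu$-disk of radius $e^\ell a$ centered at }g(z).
\end{equation}
The \emph{$cs$-disks} are the corresponding objects for $g^{-1}$.

\subsection{Connecting disks}

\begin{Lema}\label{l.connect}
For small $\delta>0$ there is $\varrho=\delta^C\le\delta^2$ with the following property. Let $g\in\U$, $x\in M$, and let $\Delta$ be a $cu$-disk of radius $a$. For every $l\geq C\log(1/(a\delta))$, the set $g^l(\Delta)$ contains a $cu$-disk of radius $\varrho$ centered at a point of $W^s_\delta(x)$.
\end{Lema}

We call the resulting disk an \emph{entry disk} at $x$.

\begin{proof}
Let $p$ be the center of $\Delta$ and $k_1=\lceil C\log(1/a)\rceil$. There is $y\in W^u_{ca}(p)$ such that $g^{k_1}y$ satisfies \eqref{SH}. If $c$ is small, the local stable leaf of $y$ meets $\Delta$ at a point $y'$ within $a/2$ of $p$. Moreover, for a constant $a_0>0$, we have $\lambda_g\geq\lambda_g(g^ky)-\chi_0/2$ on every $cu$-disk of radius $a_0$ centered at $g^ky'$. Start with a disk of radius $aA^{-k_1}/2$ at $g^{k_1}y'$, and apply \eqref{grow} repeatedly, cutting the radius down to $a_0$ when necessary. We find that $g^k(\Delta)$ contains a $cu$-disk $\Delta_1$ of radius $a_1=a_0e^{-C_0}$, for every $k\geq C\log(1/a)$.

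The stable leaves of $f_0$ are dense. So, reducing $\U$, there is $R_1$ such that every stable disk of radius $R_1$ meets every $cu$-disk of radius $a_1$ within $a_1/2$ of its center. Take the least $k_2$ with $R_1\nu^{k_2}\le\delta$. Then $W^s_{R_1}(g^{-k_2}x)$ meets $\Delta_1$ in this way. Hence $g^{k_2}(\Delta_1)$ contains a disk of radius $a_1A^{-k_2}/2\geq\delta^C$ centered on $W^s_\delta(x)$.
\end{proof}

\begin{Lema}\label{l.pass}
Let $g\in\U$ and $x\in M$. Suppose that, for $0\le k<n$, we have $\lambda_g\geq\ell_k$ on $B(g^kx,3\delta)$ and $b_k:=\ell_k+\dots+\ell_{n-1}\geq-1$. Put $b_n=0$.
\begin{enumerate}
\item Every entry disk at $x$ contains a set $\Delta'$ such that $g^n(\Delta')$ is a $cu$-disk of radius $\varrho^2$ and
$$d(g^ky,g^kx)\le\delta\nu^k+C\varrho^2e^{-b_k}\le2\delta\qquad(y\in\Delta',\ 0\le k\le n).$$
\item Let $g'\in\U$ be $C^0$-close to $g$, depending only on $g,n,\delta$. Every entry disk at $x$ for $g'$ contains a set whose $k$-th $g'$-iterate lies in $B(g^kx,3\delta)$ for $0\le k\le n$, and whose $n$-th iterate is a $cu$-disk of radius $\varrho^2$.
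\end{enumerate}
\end{Lema}

\begin{proof}
For (1), apply \eqref{grow} along the orbit of the center, with radii $\varrho^2e^{-b_k}$.

In (2), the $g$-orbit of the center stays within $3\delta/2$ of that of $x$. The construction for $g$, with radii $\varrho^{3/2}e^{-b_k}$, gives a set $\Delta''$. The boundary of $g^n(\Delta'')$ is at distance at least $c\varrho^{3/2}$ in $M$ from the image of the center. The same then holds for $g'^n(\Delta'')$, with $c/2$ in place of $c$. This set is tangent to the cones, so it contains a $cu$-disk of radius $\varrho^2$.
\end{proof}

\subsection{Partition sums}

Let $Z_n(g,\phi,\rho)$ be the supremum of $\sum_{x\in E}e^{S_n\phi(x)}$ over all $(n,\rho)$-separated sets $E$.

\begin{Prop}\label{p.Z}
If $g\in\U$ has size $\Lambda$, $\phi\in\K$ and $\rho<1$, then
$$Z_n(g,\phi,\rho)\le(n\Lambda/\rho)^Ce^{nP(g,\phi)} .$$
Moreover, $\liminf P(g',\phi)\geq P(g,\phi)$ as $g'\in\U$ tends to $g$ in the $C^0$ topology.
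\end{Prop}

\begin{proof}
We prove the inequality with $P(g',\phi)$ on the right, for all $g'\in\U$ that are $C^0$-close to $g$, depending on $g$, $n$ and $\rho$. Both assertions follow from this.

Call a segment $x,\dots,g^jx$ \emph{ascending} if $S_j\lambda_g(x)\geq S_i\lambda_g(x)$ for $0\le i\le j$. Put $\rho'=\min\{\rho/2,n^{-1/\alpha}\}$. For $j\le n$, let $E_j$ be a maximal $\rho'$-separated family of ascending segments of length $j$. Choose $\delta=(\rho/(n\Lambda))^C$ so that $10\delta\le\rho'$ and $\lambda_g$ varies by at most $1/n$ on balls of radius $3\delta$. Then Lemma~\ref{l.pass} applies to these segments, with $\ell_k=\lambda_g(g^kx)-1/n$.

We alternate Lemmas~\ref{l.pass} and~\ref{l.connect}, with transition time $l=\lceil C\log(1/\delta)\rceil$. For any $q$ elements of $E_j$, this gives a $g'$-orbit that follows them in turn within $3\delta$. These orbits are $(q(j+l),\delta)$-separated. Each segment and its transition change the Birkhoff sum by at most $Cl$. Letting $q\to\infty$, we obtain
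$$\sum_{x\in E_j}e^{S_j\phi(x)}\le e^{jP(g',\phi)+Cl}.$$

Now cut an arbitrary segment of length $n$ at a time $j$ where $S_j\lambda_g$ is maximal. The first part is ascending for $g$. The second, read backwards, is ascending for $g^{-1}$. Each part is within $\rho'$ of a member of the corresponding maximal family, whose Birkhoff sum differs from its own by at most $C$. On an $(n,\rho)$-separated set, the time $j$ and these two members determine the point. Summing over $j$ finishes the proof.
\end{proof}

We shall also need to count pseudo-orbits. Fix $b\le N$, $\rho$, and a maximal $(b,\rho)$-separated set $E$ for $g$. A \emph{model} is a sequence $y=(y_j)$ of length $N$ obtained by concatenating $g$-orbit segments of length $b$ that start in $E$, the last one being truncated. Write $\phi(y)=\sum_j\phi(y_j)$. A sequence \emph{follows} $y$ if it stays within $2\rho$ of it. Every pseudo-orbit of $g$ with jumps at most $\rho A^{-b}$ follows a model. By Proposition~\ref{p.Z},
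\begin{equation}\label{models}
\log\sum_ye^{\phi(y)}\le NP(g,\phi)+Cb+C\,\frac Nb\log\frac{b\Lambda}\rho .
\end{equation}

The maps in $\U$ are entropy expansive with a common constant $\rho_0$ \cite{LVY}. By \cite{Bo72}, their entropy functions are upper semicontinuous, so equilibrium states exist. Also, partitions of diameter at most $\rho_0$ carry the full entropy of every invariant measure.

\begin{Lema}\label{l.ent}
Let $g\in\U$, $\phi,\psi\in\K$ and $4\rho\le\rho_0$. Let $\mu$ be an equilibrium state for $(g,\psi)$. Let $\mathcal Y$ be a finite family of sequences indexed by $N$ consecutive times. Suppose that the orbit of each $x$ follows a measurably chosen $y(x)\in\mathcal Y$. Then every function $\Phi\colon\mathcal Y\to\mathbb R$ satisfies
$$\int\Phi(y(x))\,d\mu\le\log\sum_{y\in\mathcal Y}e^{\phi(y)+\Phi(y)}-NP(g,\phi)+N\big(2\|\phi-\psi\|_0+C\rho^\alpha\big).$$
\end{Lema}

\begin{proof}
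The level sets of $y(\cdot)$ have diameter at most $\rho_0$ in the dynamical metric of these $N$ times. Applying \cite{Bo72} to $g^N$, we see that their entropy $H$ is at least $Nh_\mu(g)$. By Jensen's inequality,
$$H+\int\big(\phi(y(x))+\Phi(y(x))\big)\,d\mu\le\log\sum_ye^{\phi(y)+\Phi(y)} .$$
It remains to use $h_\mu(g)+\int\phi\,d\mu\geq P(g,\phi)-2\|\phi-\psi\|_0$.
\end{proof}

\section{Hyperbolic equilibrium states}\label{s.hyp}

\subsection{Unstable entropy}

We use the unstable entropy $h^u_\mu(f)$ and the unstable pressure $P^u(f,\psi)$. The latter is the supremum, over local unstable leaves, of the pressure defined by separated subsets of the leaf. The following facts are proved in \cite{HHW,HWZ}.
\begin{itemize}
\item The function $\mu\mapsto h^u_\mu(f)$ is affine and upper semicontinuous, and $0\le h^u_\mu\le h_\mu$.
\item For ergodic $\mu$, the conditional measures on unstable leaves give almost every leafwise dynamical ball of length $n$ mass $e^{-nh^u_\mu+o(n)}$, for each small fixed radius.
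\item $P^u(f,\psi)=\sup_\mu\{h^u_\mu(f)+\int\psi\,d\mu\}$ for every continuous $\psi$.
\end{itemize}
Consequently $h^u$ integrates over ergodic decompositions and, by convex duality,
\begin{equation}\label{dual}
h^u_\mu(f)=\inf_{\psi\in C^0(M)}\Big\{P^u(f,\psi)-\int\psi\,d\mu\Big\}.
\end{equation}

\begin{Lema}\label{l.usc}
Let $f\in\U$, let $\psi$ be continuous, and let $p>P^u(f,\psi)$. If $g\in\U$ is $C^0$-close to $f$, then every $g$-ergodic $\mu$ with $\lambda^c(\mu)\le0$ satisfies $h_\mu(g)+\int\psi\,d\mu\le p$.
\end{Lema}

\begin{proof}
Fix a small $\rho$, and call the disks $W^u_\rho(x)$ \emph{plaques}. For each $x$ there are $n\geq1$ and finitely many points $y$ such that the sets $f^{-n}W^u_{\rho/2}(y)$ cover $W^u_{2\rho}(x)$ and
$$\sum_y\exp\Big(\sup_{f^{-n}W^u_{2\rho}(y)}S_n\psi-np\Big)<1 .$$
Local unstable leaves are uniformly Lipschitz graphs, and they converge uniformly when $g\to f$ in $C^0$ within $\U$. Indeed, two points of a limit graph stay close under all backward iterates of $f$, with displacement in the unstable cone, so they lie in one unstable leaf. By compactness, for $g$ close to $f$, every plaque of $g$ is covered by sets $g^{-n}(\text{plaque})$, with $n$ bounded, whose weights $\exp(\sup S_n\psi-np)$ have sum at most one. Iterate these covers, stopping when the total time first exceeds $N+C\log(1/\delta)$. Thus, for each $\delta>0$, every plaque is covered by sets $B$ that have diameter at most $\delta$ up to time $N$, with
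\begin{equation}\label{ucover}
\sum_Be^{\sup_BS_N\psi}\le e^{Np+o(N)} .
\end{equation}

Fix $\eps>0$. For large $N$, the points $x$ such that $S_N\psi(x)\geq N(\int\psi\,d\mu-\eps)$ and $S_k\lambda_g(x)\le\eps N$ for all $k\le N$ form a set of measure at least $1/2$. Let $\delta$ be small. Apply \eqref{grow} to $g^{-1}$, with radius $\delta\exp(S_k\lambda_g(x)+k\eps-2\eps N)$ at $g^kx$. We obtain a $cs$-disk of radius $\delta e^{-2\eps N}$ at $x$ whose first $N$ iterates stay $C\delta$-close to those of $x$. Every such disk meets one of a fixed family of $e^{C\eps N}$ plaques. By \eqref{ucover}, our set is covered by $\exp(N(p-\int\psi\,d\mu+C\eps))$ dynamical balls of length $N$ and radius $C\delta$. Katok's entropy formula \cite{Ka} gives the result.
\end{proof}

\subsection{Detours at hyperbolic times}

\begin{Prop}\label{p.gain}
Let $f\in\U$ be $C^2$, let $\phi\in\K$, and let $\mu$ be an ergodic equilibrium state with $\lambda^c(\mu)>0$. Then $h^u_\mu(f)<h_\mu(f)$, and $\mu$ has full support.
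\end{Prop}

\begin{proof}
Put $\chi=\lambda^c(\mu)/2$. Call $j$ a \emph{hyperbolic time} of $x$ if $S_j\lambda_f(x)-S_i\lambda_f(x)\geq\chi(j-i)$ for $0\le i<j$. By the Pliss Lemma (see \cite{ABV}), there is $\vartheta>0$ such that these times have lower density larger than $\vartheta$ almost everywhere. By \cite{Ka}, there is a hyperbolic periodic point $o$ with expanding center. Choose $\delta$ so small that $\lambda_f$ varies by at most $\chi/2$ on balls of radius $3\delta$, and that a point whose iterates eventually stay $10\delta$-close to those of $o$ lies in $W^s(o)$.

We first find $a>0$ and $L_0$ with the following property.
\begin{itemize}
\item[$(*)$] For every $x$, every $cu$-disk $\Delta$ of radius $\varrho^2$ contains a $cu$-disk of radius $a$, no point of which stays $3\delta$-close up to time $L_0$ to the orbit of a point of $W^u_{10\delta}(x)$.
\end{itemize}
The union of the disks $W^s_{20\delta}(y)$, for $y\in W^u_{10\delta}(x)$, is a topological disk of codimension one, and so it is nowhere dense. Let $p$ be the center of $\Delta$. Since $W^s(o)$ is dense, it has a point $z$ outside this union with $d(z,p)<c\varrho^2$. A point that stays $6\delta$-close to $z$ forever lies in $W^s(o)$, hence in $W^s_{20\delta}(z)$, hence not in $W^u_{10\delta}(x)$. By compactness, all points of $W^u_{10\delta}(x)$ separate from $z$ by more than $6\delta$ before some time $L_0$. The same $z$ and $L_0$ work for nearby pairs $(p,x)$, so $L_0$ can be taken uniform. Finally, $W^s_\delta(z)$ meets $\Delta$ near its center, and a small disk around the intersection point satisfies $(*)$.

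Let $L\geq L_0$ be a transition time given by Lemma~\ref{l.connect} for disks of radius $a$. Suppose that $h^u_\mu=h_\mu$, and write $P=P(f,\phi)$. For $\eps>0$ and large $N$, there is an $(N,10\delta)$-separated set $E$ in a single disk $W^u_\delta(x_0)$ such that
$$\sum_{x\in E}e^{S_N\phi(x)}\geq e^{N(P-\eps)}$$
and each $x\in E$ has at least $\vartheta N/L$ hyperbolic times in $[1,N-L]$ in one residue class modulo $L$. We may take the same class for all $x$, since this costs only a factor $L$ in the sum.

Fix a small $t>0$. Given $x\in E$ and a set $J$ of $q=\lfloor tN\rfloor$ of these times, we construct an orbit $y(x,J)$ of length $N+qL$. Starting from an entry disk at $x$, follow $x$ up to the first $j\in J$, by Lemma~\ref{l.pass} with $\ell_k=\lambda_f(f^kx)-\chi/2$. Pass to the subdisk given by $(*)$ for $f^jx$. In $L$ steps, return to an entry disk at $f^jx$. Continue in the same way, and at the end take the center of the last entry disk. The shadowing errors decay exponentially away from the ends of each segment. So there is $B$, independent of $N$, $t$ and $\eps$, with
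$$S_{N+qL}\phi(y(x,J))\geq S_N\phi(x)-B(q+1).$$

These orbits are $\delta$-separated. Indeed, suppose that $y(x,J)$ and $y(x',J')$ stay $\delta$-close. If $J=J'$, then $x$ and $x'$ stay $5\delta$-close, so $x=x'$. Otherwise, let $j$ be the first time that belongs to just one of the two sets, say to $J$. Then $x$ and $x'$ stay $5\delta$-close up to time $j$, so $f^jx'\in W^u_{10\delta}(f^jx)$. During the next $L$ steps, $y(x',J')$ stays $2\delta$-close to the orbit of $f^jx'$. This contradicts $(*)$.

For each $x$ there are at least $(\vartheta/(Lt))^q$ sets $J$. Letting $N\to\infty$ and $\eps\to0$, we get
$$(1+tL)P\geq P+t\log\frac{\vartheta}{Lt}-Bt ,$$
which is false for small $t$.

If the support of $\mu$ misses a point $x_*$, take $10\delta$ smaller than the distance between them. Choose $E$ in the support by Katok's entropy formula; the scale may be kept fixed because $f$ is entropy expansive. Let each detour pass through an entry disk at $x_*$. The orbits are again separated, and we reach the same contradiction.
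\end{proof}

\subsection{Limits of equilibrium states}

\begin{Prop}\label{p.lim}
Let $f\in\U$ be $C^2$. Suppose that $g_k\in\U$ tends to $f$ in $C^0$ and that $\phi_k\in\K$ tends uniformly to $\phi$. Let $\mu_k$ be ergodic equilibrium states for $(g_k,\phi_k)$, with $\lambda^c(\mu_k)\le0$ and $\mu_k\to\mu$. Then $\mu$ is an equilibrium state for $(f,\phi)$, $h_{\mu_k}(g_k)\to h_\mu(f)$, and almost every ergodic component of $\mu$ has $\lambda^c\le0$. The same holds with both inequalities reversed.
\end{Prop}

\begin{proof}
Lemma~\ref{l.usc} and \eqref{dual} give $\limsup h_{\mu_k}(g_k)\le h^u_\mu(f)$. By Proposition~\ref{p.Z},
$$P(f,\phi)\le\liminf P(g_k,\phi_k)\le\limsup P(g_k,\phi_k)\le h^u_\mu(f)+\int\phi\,d\mu\le P(f,\phi).$$
So $\mu$ is an equilibrium state with $h^u_\mu=h_\mu$, and the entropies converge. Almost every ergodic component is then an equilibrium state with $h^u=h$. By Proposition~\ref{p.gain}, its exponent is not positive. For the last assertion, use the inverse maps.
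\end{proof}

\section{Oscillation of the central derivative}\label{s.osc}

Choose finitely many charts $\xi=(\xi_1,\dots,\xi_d)$ onto neighborhoods of $[-3,3]^d$ such that the sets $\xi^{-1}([-1,1]^d)$ cover $M$. We take them so that $E^c_{f_0}$ points almost along $(1,\dots,1)$. Then every coordinate function increases at a definite rate along the center.

Next fix $\beta>0$, small in terms of these charts and of the constants of partial hyperbolicity. Let $X$ be a smooth vector field close to the positive unit field of $E^c_{f_0}$, and let $X_s$ be its flow. Reducing $\U$, we may assume that for each $g\in\U$ the central coordinate of $X$ lies in $[2/3,3/2]$, and its stable and unstable components have norm at most $\beta$.

\subsection{Comparing orbits}

\begin{Lema}\label{l.comp}
Let $g\in\U$. For $-n\le j\le2n$, let $x_j\in M$ and $v_j=(v^s_j,t_j,v^u_j)\in T_{x_j}M$, with $\|v_j\|\le1$. Suppose that
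$$v_{j+1}=B_jv_j+\tau X(x_{j+1})+e_j,\qquad\|e_j\|\le\varpi(\|v_j\|+|\tau|)+\zeta ,$$
where $\varpi\le\beta$. Suppose also that the linear isomorphisms $B_j$ respect the splitting of $g$ and act on each bundle as $Dg(x_j)$ does, up to an isometry that preserves the central orientation. Put $\zeta'=C(\zeta+\nu^{n/2})$. Then, for $0\le j\le n$,
\begin{gather}
\|v^s_j\|+\|v^u_j\|\le C\beta(|t_j|+|\tau|)+\zeta',\label{su}\\
t_{j+1}=a_jt_j+b_j\tau+e_j',\label{cen}
\end{gather}
where $|\log a_j-\lambda_g(x_j)|\le C\varpi$, $b_j\in[1/2,2]$ and $|e'_j|\le\zeta'$. The constant $C$ does not depend on $\beta$ or $X$.
\end{Lema}

\begin{proof}
Put $p_j=\|v^u_j\|$ and $q_j=\max\{\|v^s_j\|,|t_j|,C_1|\tau|,\zeta/\beta\}$, and let $m_j=\max\{1,e^{\lambda_g(x_j)}\}$. If $C_1$ is large and $\beta$ is small, then
$$p_{j+1}\geq\nu^{-1}m_jp_j-C\beta(p_j+q_j),\qquad q_{j+1}\le\nu^{-1/4}m_jq_j+C\beta p_j .$$
So, for a large constant $C_2$, the inequality $p_j\geq C_2\beta q_j$ passes from $j$ to $j+1$ and implies $p_{j+1}\geq\nu^{-1/2}p_j$. Since $p_{2n}\le C$, we get $p_j\le C_2\beta q_j+C\nu^{n/2}$ for $j\le n$. Reversing time gives the corresponding bound for $v^s_j$ when $j\geq0$. Adding the two bounds proves \eqref{su}. It follows that the central coordinate of $e_j$ is at most $C\varpi(|t_j|+|\tau|)+\zeta'$. Absorbing the first two terms into $a_j$ and $b_j$ gives \eqref{cen}.
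\end{proof}

\subsection{A sublinear estimate}

For a map $g$, put
$$\osc_n(x)=\max_{0\le i\le k\le n}|S_k\lambda_g(x)-S_i\lambda_g(x)| .$$

\begin{Prop}\label{p.osc}
Let $g_0$ have size $\Lambda$, and suppose that $g_s=X_s\circ g_0\in\U$ for $0\le s\le1/\Lambda$. Then there is $s$ in this interval with the following property. Every non-hyperbolic ergodic equilibrium state $\mu$ of $g_s$, for any potential in $\K$, satisfies
$$\frac1n\int\osc_n\,d\mu\le C\Big(\sqrt{\frac{\log(n\Lambda)}n}+n^{-\gamma}\Big)\qquad\text{for all }n\geq1,$$
where $\gamma=\alpha/(3d)$.
\end{Prop}

\begin{proof}
Write $S_j=S_j\lambda_{g_s}(x)$. We first estimate the depth of the deepest valley,
$$D_n(x)=\max_{0\le i\le j\le k\le n}\min\{S_i-S_j,\ S_k-S_j\}.$$
We will find $s$ such that all equilibrium states of potentials in $\K$ satisfy
\begin{equation}\label{depth}
\int D_n\,d\mu\le C\big(\sqrt{n\log(n\Lambda)}+n^{1-\gamma}\big)\qquad\text{for all }n.
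\end{equation}
Since $D_n\le Cn$, we only need to consider $n\geq\log(n\Lambda)$. Put
$$N=3n+1,\qquad\rho=(n\Lambda)^{-2},\qquad b=\big\lceil\sqrt{n\log(n\Lambda)}\,\big\rceil .$$

\emph{Step 1: a deep valley determines the parameter.} Suppose that orbits of $g_s$ and $g_{s'}$ stay $4\rho$-close at the times $-n,\dots,2n$, and that the first one has $D_n=D>0$, attained at $i<j<k$. Apply Lemma~\ref{l.comp} to their displacement in exponential charts, with $\tau=s'-s$, $\zeta=0$ and $\varpi=C\Lambda\rho$. The products $A_p=a_0\cdots a_{p-1}$ equal $e^{S_p}$ up to a bounded factor, and
$$\frac{t_k}{A_k}-\frac{t_i}{A_i}=\sum_{p=i}^{k-1}\frac{b_p\tau+e'_p}{A_{p+1}} .$$
If $|\tau|\geq4\zeta'$, all numerators have the sign of $\tau$ and modulus at least $|\tau|/4$. Keeping only the term $p=j-1$, we get $|\tau|\le Ce^{-D}$. Otherwise $|\tau|\le C\nu^{n/2}$. Since $D\le Cn$, in both cases $|\tau|\le Ce^{-cD}$.

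\emph{Step 2: choice of the parameter.} Fix $\phi\in\K$. Divide $[0,1/\Lambda]$ into equal intervals $J$ whose length is comparable to a small multiple of $\rho A^{-b}$. Choose $s_J\in J$ such that
$$P_J:=P(g_{s_J},\phi)\le\inf_{s\in J}P(g_s,\phi)+1/n .$$
For $s\in J$, every $g_s$-orbit follows a model $y$ of $g_{s_J}$ at the times $-n,\dots,2n$. Let $I_y$ be the set of $s\in J$ for which some $g_s$-orbit follows $y$. Let $D_y$ be the supremum of $D_n$ over all these orbits. By Step 1, $I_y$ has diameter at most $Ce^{-cD_y}$. For $s\in J$, put
$$V_{n,\phi}(s)=\sum_{y\,:\,s\in I_y}e^{\phi(y)-NP_J+cD_y}.$$
By \eqref{models}, the average of $V_{n,\phi}$ over $J$ is at most $C|J|^{-1}\sum_ye^{\phi(y)-NP_J}\le e^{Cb}$.

By rounding values on a grid, we find an $n^{-\gamma}$-dense set $\K_n\subset\K$, for the uniform norm, with $\log\#\K_n\le C\sqrt n$. By Markov's inequality and a union bound, there is $s$ such that
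$$V_{n,\phi}(s)\le10n^2\,\#\K_n\,e^{Cb}\qquad\text{for all $n$ as above and all }\phi\in\K_n .$$
Now \eqref{depth} follows from Lemma~\ref{l.ent}, with $\mathcal Y=\{y:s\in I_y\}$ and $\Phi(y)=cD_y$.

\emph{Step 3: from valleys to oscillation.} Let $u_n=\max_{0\le i\le k\le n}(S_k-S_i)$ be the largest rise. We claim that
$$u_{2n}\geq u_n+u_n\circ g_s^n-D_{2n}.$$
Take the largest rise in each half. If the fall between them is at most $D_{2n}$, join them. Otherwise the second rise is at most $D_{2n}$, and the first one suffices.

If $\mu$ is ergodic and $\lambda^c(\mu)=0$, then $\frac1n\int u_n\,d\mu\to0$ by the Ergodic Theorem. Integrating the claim and telescoping, we obtain
$$\frac1n\int u_n\,d\mu\le\sum_{j\geq1}\frac1{2^jn}\int D_{2^jn}\,d\mu .$$
The same argument applies to the largest fall. Together with \eqref{depth}, this proves the proposition.
\end{proof}

\section{Proof of Theorem B}\label{s.B}

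Let $\mathcal D_\K$ be the set of $C^\infty$ maps in $\mathcal S$ for which all ergodic equilibrium states of all potentials in $\K$ are hyperbolic. The next three subsections prove the following.

\begin{Prop}\label{p.dense}
The set $\mathcal D_\K$ is dense in $\mathcal S$.
\end{Prop}

By the Kupka--Smale Theorem, it suffices to approximate a $C^\infty$ map $f\in\U$ whose periodic points are all hyperbolic. Put $\kappa=\theta/20$ and $k_0=\lceil1/\kappa\rceil$. We choose constants in the following order.
\begin{itemize}
\item A large integer $T$. The perturbation will have $C^1$ size $C/T$.
\item A number $\eps_0>0$ such that $e^{4T\eps_0}\le3/2$ and every periodic orbit of $f$ with period less than $T$ has $|\lambda^c|>2\eps_0$.
\item A large $K$, then a small $\eps$, and then a small $\rho$.
\end{itemize}
Finally we let $r\to0$; the notation $o(\cdot)$ refers to this limit. Define
$$n=\Big\lceil K\log\frac1r\Big\rceil,\quad m=\Big\lfloor\kappa\log_A\frac1r\Big\rfloor,\quad\zeta=r^{1-\kappa},\quad w=r^{1-2\kappa},\quad R=r^{1-5\kappa}.$$
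Then $\zeta\ll w\ll R$ and $R^{1+\theta}\ll r^{1+\kappa}$. Since $K$ is large, we also have $\nu^{n/2}\le\zeta$ and $m\le n/2$.

\subsection{Walls}

For each of our charts $\xi$, each $i\le d$ and each integer $l$ with $|lR|\le2$, define a \emph{wall}
$$\{x:\ \xi(x)\in[-2,2]^d,\ \xi_i(x)=R(l+\omega_{\xi,i,l})\},\qquad\omega_{\xi,i,l}\in[0,1].$$
There are at most $C/R$ walls, and all of them are transverse to the center.

Put $f_s=X_s\circ f$ for $0\le s\le r^\kappa$. An \emph{$s$-chain} is a sequence $(x_j)_{-n\le j\le2n}$ with $d(x_{j+1},f_s(x_j))\le\zeta$. It is \emph{neutral} if the sum of $\lambda_f(x_j)$ over every interval of times has modulus at most $\eps n$. It \emph{hits} a wall at a time $j\in[0,n]$ if $x_j$ is within $2w$ of that wall.

\begin{Lema}\label{l.walls}
For small $r$ there is a choice of $s$ and $\omega$ with the following property. Let $g\in\U$ satisfy $d_{C^0}(g,f_s)\le\zeta$, and let $\mu$ be an equilibrium state of $g$ for a potential in $\K$. Then the points whose $g$-orbit is neutral and has at least $k_0$ hitting times form a set of $\mu$-measure at most $1/4$.
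\end{Lema}

\begin{proof}
Use the models of $f$ with $N=3n+1$ and $b=\lceil\sqrt n\rceil$. For small $r$, every chain follows a model. By \eqref{models},
\begin{equation}\label{total}
\log\sum_ye^{\phi(y)}\le NP(f,\phi)+o(n).
\end{equation}
Choose $s$ and all the $\omega_{\xi,i,l}$ independently and uniformly. Call a model \emph{bad} if it is followed by a neutral $s$-chain with at least $k_0$ hitting times. We show that each model $y$ is bad with probability at most $r^\kappa$.

Suppose that an $s$-chain $(x_j)$ and an $s'$-chain $(x'_j)$ follow $y$. Lemma~\ref{l.comp} applies to their displacement, with $g=f$, $\tau=s'-s$ and $\zeta'\le C\zeta$. For small $\rho$ and $r$, we have $|\log a_j-\lambda_f(x_j)|\le\eps$. Since coordinate functions increase along the center, \eqref{su} gives
\begin{equation}\label{coord}
|t_j|\le C\big(|\xi_i(x'_j)-\xi_i(x_j)|+\beta|\tau|+\zeta\big)\qquad(0\le j\le n)
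\end{equation}
in any of our charts around $x_j$, with $C$ independent of $\beta$.

\emph{One wall is hit twice.} Fix $\omega$, a wall, and two times $j<k$. Suppose that both chains hit this wall at both times, and that $\tau\geq0$. By \eqref{coord}, $|t_j|$ and $|t_k|$ are at most $C\beta\tau+Cw$. If $\tau/w$ is larger than a suitable constant, \eqref{cen} gives $t_{j+1}\geq\tau/4$, and then by induction $t_k\geq\tau/4$. This is impossible, as $\beta$ is small. So the parameters $s$ in question form a set of diameter at most $Cw$. Summing over walls and times, this case has probability at most
$$Cn^2R^{-1}w\,r^{-\kappa}=Cn^2r^{2\kappa}.$$

\emph{At least $k_0$ different walls are hit.} Fix $s$, so that $\tau=0$, and fix a chart around $y_0$. Take two neutral chains that follow $y$, with $|\xi_1(x'_0)-\xi_1(x_0)|\le\zeta$. Products of consecutive $a_j$ are at most $e^{2\eps n}$. By \eqref{su}, \eqref{cen} and \eqref{coord}, the chains stay within $e^{3\eps n}\zeta$ of each other during $[0,n]$. This is at most $w$ if $\eps\le\kappa/(4K)$. Thus there are $C/r$ chains, chosen independently of $\omega$, that approximate within $w$ all neutral chains following $y$.

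A given point is within $3w$ of a given wall with probability at most $Cw/R$, and this probability is zero for all but $C$ walls. Different walls are independent. So this case has probability at most
$$Cr^{-1}(Cnw/R)^{k_0}\le Cr^{-1+2\kappa k_0}\le Cr .$$

This proves the bound $r^\kappa$. Fix a finite $\eps$-dense subset of $\K$. By Markov's inequality, for small $r$ there are $s$ and $\omega$ such that each $\phi$ in this subset satisfies
$$\sum_{y\text{ bad}}e^{\phi(y)}\le r^{\kappa/2}\sum_ye^{\phi(y)} .$$
Apply Lemma~\ref{l.ent}, with $\Phi=\frac\kappa2\log\frac1r$ on bad models and $\Phi=0$ on the others. By Proposition~\ref{p.Z}, $P(g,\phi)\geq P(f,\phi)-\eps$ for small $r$. Using \eqref{total}, we get
$$\frac\kappa2\log\frac1r\cdot\mu\{x:y(x)\text{ is bad}\}\le C\eps n .$$
So this measure is at most $C\eps K/\kappa$, which is less than $1/4$ for small $\eps$.
\end{proof}

\subsection{The perturbation}

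Fix these walls and this parameter, and write $F=f_s$.

\begin{Lema}\label{l.lock}
For small $r$ there is a $C^\infty$ diffeomorphism $g_0$ of size $r^{-2}$, with $d_{C^1}(g_0,f)\le C/T$ and $d_{C^0}(g_0,F)\le\zeta/2$, that has the following property. Let $g=X_{s'}\circ g_0$, where $0\le s'\le r^2$. If the $g$-orbit of $x$ is neutral and has fewer than $k_0$ hitting times, then
$$\osc_n(x)\geq\frac n{8Tk_0}.$$
\end{Lema}

\begin{proof}
\emph{Step 1: a central scale.} With Birkhoff sums taken along $F$, define
$$\sigma(x)=r\exp\Big(-\frac1m\sum_{k=0}^{m-1}S_k\lambda_F(x)\Big).$$
Then $r^{1+\kappa/2}\le\sigma\le r^{1-\kappa/2}$, and
\begin{equation}\label{sigma}
e^{\lambda_F(x)}\,\frac{\sigma(x)}{\sigma(Fx)}=\exp\Big(\frac1mS_m\lambda_F(x)\Big).
\end{equation}
Since $m(A^mR)^\theta\to0$, the function $\log\sigma$ varies by $o(1)$ on balls of radius $CR$.

Call $x$ \emph{slow} if $|S_m\lambda_F(x)|\le\eps_0m$. For any constant $B$ and small $r$,
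\begin{equation}\label{aper}
x\text{ is slow and }0<j<T\ \Longrightarrow\ d(F^jx,x)>BR .
\end{equation}
Otherwise, $d(F^{j+i}x,F^ix)\le BRA^m=o(1)$ for all $0\le i\le m$. The fixed points of $f^j$ are finite in number, so the points $F^ix$ would follow a single periodic orbit of $f$ within $o(1)$. This contradicts the choice of $\eps_0$.

\emph{Step 2: cells.} Let $Y$ be the set of points at distance at least $w$ from all walls. Two points are in the same \emph{cell} if they are joined by a sequence in $Y$ with steps shorter than $w$. Such a step cannot cross a wall, so cells have diameter at most $CR$. Distinct cells are at distance at least $w$.

In each cell $Q$ choose a point $z_Q$. Let $t_Q(x)$ be the central coordinate of $\exp_{z_Q}^{-1}x$ in the splitting of $F$, divided by $\sigma(z_Q)$. Suppose that a slow point of $Q$ is mapped by $F$ into the cell $Q'$. Since the splitting is H\"older continuous, there is an increasing affine map $L_{QQ'}$ of $\mathbb R$ such that, on $B(z_Q,CR)$,
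\begin{equation}\label{aff}
t_{Q'}\circ F=L_{QQ'}\circ t_Q+O(R^{1+\theta}r^{-1-\kappa})=L_{QQ'}\circ t_Q+o(1).
\end{equation}
Its slope is $e^{\lambda_F(z_Q)}\sigma(z_Q)/\sigma(z_{Q'})$. By \eqref{sigma}, this lies in $[e^{-2\eps_0},e^{2\eps_0}]$.

\emph{Step 3: markers.} Take a maximal $R$-separated subset of $M$, and assign to each cell $Q$ a point of this subset nearest to $z_Q$. Join two distinct points $p,p'$ of the subset if $d(F^jp,p')\le CA^TR$ for some $0<j<T$. The degrees of this graph are bounded independently of $r$. So it has a proper coloring by $q$ colors, with $q$ independent of $r$. Cells inherit these colors. By \eqref{aper}, along an $F$-orbit segment of slow points of $Y$, two times with the same color are at least $T$ apart.

On such a segment, go through the colors in order. Mark each time of the current color unless a time at distance less than $T$ is already marked. Consecutive marked times are then between $T$ and $2T$ apart. Whether a time is marked depends only on the colors within distance $qT$ of it.

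Put $N_0=(q+2)T$. Let $Y'$ be the set of $x$ such that $F^jx$ is a slow point of $Y$ for all $|j|\le N_0$. The \emph{name} of $x\in Y'$ is the sequence of cells $(Q_j)_{|j|\le N_0}$ that it visits. The name determines the consecutive marked times $a\le0<b$, and hence the \emph{tower} $(Q_a,\dots,Q_b)$ of $x$ and its \emph{level} $-a$. Points with different names are at distance at least $wA^{-N_0}$.

\emph{Step 4: staircases.} Let $L$ be affine, with slope in $[2/3,3/2]$. There is a smooth increasing diffeomorphism $G$ of $\mathbb R$, with $|G-L|$, $G'$, $1/G'$ and $|G''|$ bounded by an absolute constant, such that
\begin{equation}\label{stair}
G'(t)<4\ \Rightarrow\ d(G(t),\mathbb Z)\le\tfrac1{10},\qquad d(t,\mathbb Z)\le\tfrac15\ \Rightarrow\ G'(t)\le\tfrac14 .
\end{equation}
Indeed, for $k\in\mathbb Z$ let $n_k$ be an integer nearest to $L(k)$. Then $n_{k+1}-n_k\in\{0,1,2\}$, and no three of the $n_k$ are equal. Put $G(k)=n_k$, except that a pair of equal values is replaced by $n_k-\frac1{50}$ and $n_k+\frac1{50}$. Give $G$ slope $\frac1{100}$ on $[k-\frac25,k+\frac25]$. On a remaining interval with $n_{k+1}=n_k$, use any smooth interpolation with positive slope. On the other ones, $G$ must rise by more than $0.95$ over a length $0.2$. So we can keep $G'\geq4$ except very near the endpoints. Only finitely many shapes of interpolation are needed.

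Now let $(Q_0,\dots,Q_p)$ be a tower, so that $T\le p\le2T$. Put $L_0=\mathrm{id}$ and $L_{i+1}=L_{Q_iQ_{i+1}}\circ L_i$. All these maps have slope in $[2/3,3/2]$. Choose $G$ as above for $L=L_p$. For $0\le u\le1$ and $0\le i<p$, define
$$H_u=(1-u)\,\mathrm{id}+u\,L_p^{-1}\circ G,\qquad h_i=L_i\circ H_{(i+1)/p}\circ H_{i/p}^{-1}\circ L_i^{-1}.$$
Then $\|h_i-\mathrm{id}\|_{C^1}\le C/T$ and $|h_i''|\le C$. The following composition telescopes:
\begin{equation}\label{tele}
(L_{Q_{p-1}Q_p}\circ h_{p-1})\circ\dots\circ(L_{Q_0Q_1}\circ h_0)=G .
\end{equation}

\emph{Step 5: definition of $g_0$.} Fix a name. Let $Q$ be its cell at time zero, and let $h$ be the map $h_i$ given by its tower and level. Choose a smooth function $\chi$ with values in $[0,1]$ that equals one near the points with this name and is supported within $wA^{-N_0}/3$ of them. We can take $\|D^i\chi\|=O(w^{-i})$ for $i=1,2$. In the chart $\exp_{z_Q}$, define
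$$\Psi(v)=v+\chi(v)\,\sigma(z_Q)\,\big(h(t_Q(v))-t_Q(v)\big)\,e^c ,$$
where $e^c$ is the positive unit central vector of $F$ at $z_Q$. The supports for different names are disjoint. Let $\Psi$ be the identity elsewhere.

Since $\sigma=o(\zeta)$ and $\zeta=o(w)$, we have
$$d_{C^0}(\Psi,\mathrm{id})=o(\zeta),\qquad d_{C^1}(\Psi,\mathrm{id})\le C/T,\qquad\|D^2\Psi\|=O(r^{-1-\kappa}).$$
So $g_0=F\circ\Psi$ is a diffeomorphism with the required bounds.

\emph{Step 6: the central derivative.} Let $x_j=g^jx$ be an orbit as in the statement. There is an interval $I\subset[0,n]$, of length at least $n/k_0-o(n)$, such that $x_{j+i}$ is more than $2w$ away from all walls for $j\in I$ and $|i|\le N_0$. For these indices, $d(F^ix_j,x_{j+i})=o(w)$, so the two points lie in the same cell. Also, the next $m$ iterates of $F^ix_j$ follow the $g$-orbit within $o(1)$. By neutrality, $|S_m\lambda_F(F^ix_j)|\le\eps n+o(m)$, which is at most $\eps_0m$ if $\eps$ is small.

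Therefore $x_j\in Y'$ for $j\in I$, and its name is the sequence of cells of the points $x_{j+i}$. In particular, the markings agree. So $I$ splits into consecutive towers, apart from bounded pieces at its ends.

Let $t_j$ be the coordinate of $x_j$ in its cell, and let $h_{(j)}$ be the map used at $x_j$ in Step 5. Consider a tower from time $a$ to time $b$. By \eqref{aff} and \eqref{tele},
$$t_b=G(t_a)+o(1),\qquad\prod_{j=a}^{b-1}h_{(j)}'(t_j)=(1+o(1))\,\frac{G'(t_a)}{L_p'} .$$
If $G'(t_a)\geq4$, the product is at least $2$. If $G'(t_a)<4$, then $d(t_b,\mathbb Z)\le1/5$, by \eqref{stair}. In that case, by induction, every later tower in $I$ has $G'\le1/4$ at its initial point, and its product is at most $1/2$. Thus $I$ consists of expanding towers, then at most one other tower, and then contracting towers. Taking the longer run, we find an interval $I'\subset I$ with
$$\Big|\sum_{j\in I'}\log h_{(j)}'(t_j)\Big|\geq\frac{n\log2}{4Tk_0}-o(n).$$

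For $j\in I$, in the splitting of $F$, the map $Dg(x_j)$ is within $o(1)$ of a block diagonal map with central entry $e^{\lambda_f(x_j)}h_{(j)}'(t_j)$. The norm of a vector in $E^c_g$ is comparable to its central coordinate in this splitting. Hence
$$\sum_{j\in I'}\lambda_g(x_j)=\sum_{j\in I'}\lambda_f(x_j)+\sum_{j\in I'}\log h_{(j)}'(t_j)+o(n).$$
The first sum on the right has modulus at most $\eps n$. Since $\frac14\log2>\frac18$, the lemma follows for small $\eps$.
\end{proof}

\subsection{Density}

\begin{proof}[Proof of Proposition~\ref{p.dense}]
For each small $r$, apply Proposition~\ref{p.osc} to the map $g_0$ of Lemma~\ref{l.lock}, with $\Lambda=r^{-2}$. We get a $C^\infty$ map $g^{(r)}=X_{s'}\circ g_0$. It is $C/T$-close to $f$ in $C^1$, it is $\zeta$-close to $F$ in $C^0$, and it tends to $f$ in $C^0$ as $r\to0$. We claim that $g^{(r)}\in\mathcal D_\K$ for small $r$. Since $T$ is arbitrary, this proves the proposition.

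Suppose that, along a sequence $r\to0$, the map $g^{(r)}$ has a non-hyperbolic ergodic equilibrium state $\mu_r$ for a potential in $\K$. We may assume that the potentials converge and that $\mu_r\to\mu$. Both halves of Proposition~\ref{p.lim} apply. So almost every ergodic component of $\mu$ has zero central exponent for $f$.

Fix $l$ with $\int|S_l\lambda_f|\,d\mu\le\eps l/100$. For small $r$, the corresponding integral for $\mu_r$, with sums along $g^{(r)}$, is at most $\eps l/50$. Divide $[-n,2n]$ into blocks of length $l$. Markov's inequality shows that the non-neutral orbits have $\mu_r$-measure at most $1/4$.

By Lemma~\ref{l.walls}, the hypothesis of Lemma~\ref{l.lock} then holds on a set of measure at least $1/2$. Combining that lemma with Proposition~\ref{p.osc}, we obtain
$$\frac1{16Tk_0}\le\frac1n\int\osc_n\,d\mu_r\le C\sqrt{\frac2K}+o(1).$$
The constant $C$ does not depend on $K$, and $K$ was chosen after $T$. For large $K$ this is a contradiction.
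\end{proof}

\subsection{Openness}

Let $f\in\mathcal D_\K$. We show that the conclusion of Theorem~\ref{B} holds on a $C^1$-neighborhood of $f$. Otherwise there are $g_k\to f$ in $C^1$ and ergodic equilibrium states $\mu_k$, for potentials $\phi_k\in\K$, such that $\lambda^c(\mu_k)\to0$ or $h_{\mu_k}(g_k)\to0$. We may assume that $\phi_k\to\phi$, that $\mu_k\to\mu$ and, by symmetry, that $\lambda^c(\mu_k)\le0$.

By Proposition~\ref{p.lim}, almost all ergodic components of $\mu$ are equilibrium states with non-positive exponent. Since $f\in\mathcal D_\K$, these exponents are negative. Thus $\lim\lambda^c(\mu_k)=\lambda^c(\mu)<0$. By Proposition~\ref{p.gain} for $f^{-1}$, the components have positive entropy. Thus $\lim h_{\mu_k}(g_k)=h_\mu(f)>0$. This is a contradiction.

For a transitive Anosov map, the exponents are bounded away from zero. The entropy of the unique equilibrium state is positive and continuous on the compact set $\K$. By Theorem~\ref{t.CP} and Proposition~\ref{p.dense}, these maps and the neighborhoods found above form an open and dense subset of $\mathcal T$. This proves Theorem~\ref{B}. \qed

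\section{Uniqueness for each sign}\label{s.uniq}

We use the following theorem. For a $C^2$ diffeomorphism and a H\"older continuous potential, two ergodic hyperbolic equilibrium states that are homoclinically related coincide. Here \emph{related} means that the Pesin unstable manifolds of each measure meet the Pesin stable manifolds of the other transversally, for sets of points of positive measure. This is \cite[Corollary 3.3]{BCS} for surfaces. The version in any dimension builds on the coding in \cite{BO}; see \cite[Theorem A]{LOP}.

\begin{Lema}\label{l.uniq}
If $f\in\mathcal S$ is $C^2$ and $\phi$ is H\"older continuous, there is at most one ergodic equilibrium state with $\lambda^c>0$, and at most one with $\lambda^c<0$.
\end{Lema}

\begin{proof}
If $\lambda^c>0$, the Pesin unstable manifolds are tangent to $E^c\oplus E^u$, and the Pesin stable manifolds are leaves of $W^s$. These leaves are dense, so each of them meets each such unstable manifold transversally. Thus any two ergodic measures with positive exponent are homoclinically related. The other case is symmetric.
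\end{proof}

Together with Proposition~\ref{p.gain}, this shows that the $C^2$ maps in the open set constructed for Theorem~\ref{B} satisfy all the conclusions of Theorem~\ref{A} for potentials in $\K$. We now pass to generic maps and to all potentials.

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\K_j$ be the closed ball of radius $j$ about zero in $C^{1/j}(M)$. Every H\"older continuous function belongs to $\K_j$ for all large $j$. Fix a metric for the weak-$*$ topology, and a countable basis $B_1,B_2,\dots$ of non-empty open subsets of $M$.

We claim that each $f\in\mathcal D_{\K_j}$ has an open $C^1$-neighborhood in $\mathcal S$ on which, for every $\phi\in\K_j$:
\begin{enumerate}
\item[(a)] all ergodic equilibrium states are hyperbolic and have positive entropy;
\item[(b)] any two of them whose exponents have the same sign are $1/j$-close;
\item[(c)] each of them gives positive mass to $B_1,\dots,B_j$.
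\end{enumerate}
Property (a) was proved in the last section. Take maps tending to $f$, convergent potentials in $\K_j$, and convergent ergodic equilibrium states whose exponents have a fixed sign. By Proposition~\ref{p.lim} and the definition of $\mathcal D_{\K_j}$, almost all ergodic components of the limit measure are equilibrium states with that same sign. By Lemma~\ref{l.uniq}, the limit is therefore determined by the sign and the limit potential. It has full support, by Proposition~\ref{p.gain}. So neither (b) nor (c) can fail along a sequence of maps tending to $f$.

Let $\mathcal O_j$ be the union of these neighborhoods. It is open and dense in $\mathcal S$, by Proposition~\ref{p.dense}. Let $\mathcal R$ be the union of $\bigcap_j\mathcal O_j$, the transitive Anosov maps in $\PH$, and the maps with a proper trapping region. By Theorem~\ref{t.CP}, it is residual.

Let $f\in\mathcal R$ be transitive. If $f$ is Anosov, the classical theorem \cite{Bo75} applies. Otherwise $f\in\bigcap_j\mathcal O_j$. Ergodic equilibrium states exist, by entropy expansiveness. Letting $j\to\infty$ in (a), (b) and (c) gives the remaining assertions.
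\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
If $f$ is not Anosov, then $f\in\mathcal S$. Property SH for $f$ and $f^{-1}$ gives invariant measures with $\lambda^c\geq\chi_0$ and with $\lambda^c\le-\chi_0$. Choose a $C^\infty$ function $\psi$ with $\|\psi-\lambda_f\|_0\le\chi_0/4$. For large $t$, every equilibrium state $\mu$ of $t\psi$ satisfies
$$\int\psi\,d\mu\geq\frac34\chi_0-\frac{h_{\rm top}(f)}t>\frac{\chi_0}4 ,$$
and so $\lambda^c(\mu)>0$. In the same way, the equilibrium states of $-t\psi$ have negative exponent.

Suppose that $t\psi$ had a unique equilibrium state $\mu_t$ for every $t\in\mathbb R$. Then $\mu_t$ would be ergodic. It would depend continuously on $t$, since entropy is upper semicontinuous. So $\lambda^c(\mu_t)$ would vanish for some $t$, contrary to Theorem~\ref{A}. Hence some potential $t\psi$ has more than one ergodic equilibrium state, and by Theorem~\ref{A} it has exactly two.
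\end{proof}

\begin{thebibliography}{99}

\bibitem{ABV} J. F. Alves, C. Bonatti, M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly expanding}, Invent. Math. 140 (2000).

\bibitem{ABR} A. Arbieto, W. Britto, E. Rego, \emph{On the abundance of phase transitions in dynamical systems}, arXiv:2607.09394.

\bibitem{AP} A. Arbieto, L. Prudente, \emph{Uniqueness of equilibrium states for some partially hyperbolic horseshoes}, Discrete Contin. Dyn. Syst. 32 (2012).

\bibitem{ABD} A. Avila, J. Bochi, D. Damanik, \emph{Opening gaps in the spectrum of strictly ergodic Schr\"odinger operators}, J. Eur. Math. Soc. 14 (2012).

\bibitem{BO} S. Ben Ovadia, \emph{Symbolic dynamics for non-uniformly hyperbolic diffeomorphisms of compact smooth manifolds}, J. Mod. Dyn. 13 (2018).

\bibitem{Bo72} R. Bowen, \emph{Entropy-expansive maps}, Trans. Amer. Math. Soc. 164 (1972).

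\bibitem{Bo75} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{BCS} J. Buzzi, S. Crovisier, O. Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. 195 (2022).

\bibitem{BFT} J. Buzzi, T. Fisher, A. Tahzibi, \emph{A dichotomy for measures of maximal entropy near time-one maps of transitive Anosov flows}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{CRH} P. Carrasco, F. Rodriguez Hertz, \emph{Equilibrium states for center isometries}, J. Inst. Math. Jussieu 23 (2024).

\bibitem{CFT} V. Climenhaga, T. Fisher, D. J. Thompson, \emph{Equilibrium states for Ma\~n\'e diffeomorphisms}, Ergodic Theory Dynam. Systems 39 (2019).

\bibitem{CPZ} V. Climenhaga, Ya. Pesin, A. Zelerowicz, \emph{Equilibrium measures for some partially hyperbolic systems}, J. Mod. Dyn. 16 (2020).

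\bibitem{CP} S. Crovisier, R. Potrie, \emph{Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms}, arXiv:2607.04496.

\bibitem{DHRS} L. D\'iaz, V. Horita, I. Rios, M. Sambarino, \emph{Destroying horseshoes via heterodimensional cycles: generating bifurcations inside homoclinic classes}, Ergodic Theory Dynam. Systems 29 (2009).

\bibitem{HHW} H. Hu, Y. Hua, W. Wu, \emph{Unstable entropies and variational principle for partially hyperbolic diffeomorphisms}, Adv. Math. 321 (2017).

\bibitem{HWZ} H. Hu, W. Wu, Y. Zhu, \emph{Unstable pressure and u-equilibrium states for partially hyperbolic diffeomorphisms}, Ergodic Theory Dynam. Systems 41 (2021).

\bibitem{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem{Kr} W. Krieger, \emph{On the subsystems of topological Markov chains}, Ergodic Theory Dynam. Systems 2 (1982).

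\bibitem{LOR} R. Leplaideur, K. Oliveira, I. Rios, \emph{Equilibrium states for partially hyperbolic horseshoes}, Ergodic Theory Dynam. Systems 31 (2011).

\bibitem{LVY} G. Liao, M. Viana, J. Yang, \emph{The entropy conjecture for diffeomorphisms away from tangencies}, J. Eur. Math. Soc. 15 (2013).

\bibitem{LOP} Y. Lima, D. Obata, M. Poletti, \emph{Measures of maximal entropy for non-uniformly hyperbolic maps}, arXiv:2405.04676.

\bibitem{MP} J. C. Mongez, M. J. Pacifico, \emph{Robustness and uniqueness of equilibrium states for certain partially hyperbolic systems}, arXiv:2306.12323.

\bibitem{PS} E. Pujals, M. Sambarino, \emph{A sufficient condition for robustly minimal foliations}, Ergodic Theory Dynam. Systems 26 (2006).

\bibitem{RS} I. Rios, J. Siqueira, \emph{On equilibrium states for partially hyperbolic horseshoes}, arXiv:1505.07742.

\bibitem{RRTU} F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi, R. Ures, \emph{Maximizing measures for partially hyperbolic systems with compact center leaves}, Ergodic Theory Dynam. Systems 32 (2012).

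\bibitem{SW} M. Shub, B. Weiss, \emph{Can one always lower topological entropy?}, Ergodic Theory Dynam. Systems 11 (1991).

\bibitem{TY} A. Tahzibi, J. Yang, \emph{Invariance principle and rigidity of high entropy measures}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{UVYY} R. Ures, M. Viana, F. Yang, J. Yang, \emph{Thermodynamical $u$-formalism I: measures of maximal $u$-entropy for maps that factor over Anosov}, arXiv:2011.02637.

\bibitem{Zh} Z. Zhang, \emph{On topological genericity of the mode-locking phenomenon}, arXiv:1712.02481.

\end{thebibliography}

\end{document}
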